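\documentclass[11pt]{amsart}
\usepackage[margin=1.15in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\nC}{\mathbb{C}}
\newcommand{\nP}{\mathbb{P}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sI}{\mathscr{I}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sK}{\mathscr{K}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sN}{\mathscr{N}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Span}{Span}
\DeclareMathOperator{\Sec}{Sec}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\ev}{ev}

\begin{document}

\title[Almost linear regularity bounds]{Almost linear Castelnuovo-Mumford regularity bounds for smooth varieties}
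\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Eisenbud-Goto conjecture up to a logarithmic factor for all smooth complex projective varieties: a smooth variety of degree $d\geq 2$ has regularity at most $16\,d\log_2 d$, whatever its dimension and codimension. Outside an explicitly described class of varieties, we obtain the conjectured bound up to an error $o(d)$, again uniformly in the dimension.
\end{abstract}

\maketitle

\section{Introduction}

\noindent All varieties in this paper are irreducible and defined over $\nC$. A coherent sheaf $\mathscr F$ on $\nP^r$ is $m$-regular if $H^i(\nP^r,\mathscr F(m-i))=0$ for every $i>0$. The Castelnuovo-Mumford regularity $\reg X$ of a closed subscheme $X\subset\nP^r$ is the least $m$ for which its ideal sheaf $\sI_X$ is $m$-regular. Basic properties can be found in \cite[Section 1.8]{Laz04}.

Our main result bounds the regularity of a smooth variety by an almost linear function of its degree alone.

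\begin{theorem}\label{main}
Let $X\subset\nP^r$ be a smooth nondegenerate projective variety of degree $d\geq 2$. Then
$$\reg X\leq 16\,d\log_2 d.$$
\end{theorem}

\noindent A hypersurface has regularity $d$, so the order of growth is optimal up to the logarithm. Write $n=\dim X$ and $e=\codim X$. The Eisenbud-Goto conjecture \cite{EG84} asks for the bound $\reg X\leq d-e+1$. It holds for curves by Gruson-Lazarsfeld-Peskine \cite{GLP83}, for smooth surfaces by Pinkham and Lazarsfeld \cite{Laz87}, and for surfaces with mild singularities by Niu \cite{Niu15}, whose paper is our starting point. Kwak \cite{Kwa98,Kwa00} came close to it in low dimensions. On the other hand, McCullough-Peeva \cite{MP18} showed that no polynomial in $d$ bounds the regularity of all singular varieties. For smooth varieties of arbitrary dimension, Mumford \cite{BM93} and Bertram-Ein-Lazarsfeld \cite{BEL91} proved, respectively,
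\begin{equation}\label{known}
\reg X\leq (n+1)(d-2)+2\qquad\text{and}\qquad \reg X\leq e(d-1)+1.
\end{equation}
These bounds were refined by Noma and by Kwak-Park (see \cite{KP20}). The refinements still involve the product of $d$ with $n$ or $e$. Since $n$ and $e$ can both be proportional to $d$, they give only a quadratic bound in terms of the degree.

Our proof combines generic projection with a study of varieties whose dimension is large compared with $\log d$. In Lazarsfeld's method \cite{Laz87} the error term is governed by the length and the regularity of the fibers of the projection. As in \cite{Niu15}, we control the regularity of a fiber through Loewy lengths. The difficulty is that the resulting error grows with $n$ and must be compared with $d$. We show in Section 2 that if $n\geq16\log_2d$, then $X$ is fibered over a base of dimension $k\leq\log_2d$ in varieties of very small codimension, and that its degree is at least of the order of $\binom nk$ times the degree of a fiber. The same fibration bounds the length of the fibers of a generic projection (Section 3). When $k\geq2$ the degree is then large enough to absorb the error. When $k=0$ the codimension is small and \eqref{known} applies. The case $k=1$ needs a separate argument, given in Section 4. It joins the determinantal construction of \cite{GLP83} to the vanishing argument of \cite{BEL91} and to Mumford's double point divisors.

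We do not prove the sharp conjecture. However, the same proof gives it asymptotically for all varieties outside a special class. Recall that a rational map is \emph{almost holomorphic} if it restricts to a proper morphism between dense open subsets.

\begin{theorem}\label{asym}
There is an absolute constant $C$ with the following property. Let $X$ be as in Theorem \ref{main} and set $\beta=\lfloor\log_2d\rfloor$. Then
\begin{equation}\label{asymeq}
\reg X\leq d-e+1+\frac{Cd}{\sqrt{\log_2 d}},
\end{equation}
unless $n\geq16\beta$ and $X$ has an almost holomorphic map onto a point, a curve or a surface whose general fiber has codimension at most $2\beta+2$ in its linear span. In particular, \eqref{asymeq} holds whenever $X$ has Picard number one and $e>n/8$.
\end{theorem}

Throughout the paper $X$, $n$, $e$, $d$ and $\beta$ keep the above meaning. We write $V=H^0(\nP^r,\sO_{\nP^r}(1))$, and $H$ for the hyperplane class.

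\section{Smooth varieties of small degree}

\noindent The aim of this section is to construct the fibration mentioned above. Varieties of degree at most linear in the dimension have been studied in much greater detail, see \cite{Ion08,Par24,Fed26}. Here we need less information, but in a range of degrees exponential in the dimension. Denote by $T_x\subset\nP^r$ the embedded tangent space of $X$ at $x$.

\begin{lemma}\label{tangent}
For every $x\in X$ there is a subvariety $Y_x\subset X\cap T_x$ which contains $x$ and has dimension at least $n-\beta$.
\end{lemma}

\begin{proof}
The linear forms vanishing on $T_x$ generate an ideal of $\sO_{X,x}$ contained in $\mf m_x^2$. Let $s$ be its height. Take $s$ general such forms and $n-s$ general linear forms vanishing at $x$. They form a system of parameters of colength at least $2^s$. This colength is at most $d$ by B\'ezout's theorem \cite[Section 12.3]{Ful98}. Hence $s\leq\beta$.
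\end{proof}

\begin{lemma}\label{gap}
Let $x,x'\in X$. If $\dim (T_x\cap T_{x'})\geq2\beta$, then $\dim (T_x\cap T_{x'})\geq n-2\beta$.
\end{lemma}

\begin{proof}
Each of $Y_x$ and $Y_{x'}$ meets the projective space $T_x\cap T_{x'}$ in codimension at most $\beta$. So they have a common point $z$. The tangent space of $Y_x$ at $z$ has dimension at least $n-\beta$ and lies in $T_z\cap T_x$. Thus $T_z\cap T_x$ has codimension at most $\beta$ in $T_z$. The same holds for $T_z\cap T_{x'}$, and the assertion follows.
\end{proof}

We also need the following form of the classical double point inequality.

\begin{lemma}\label{join}
Let $F\subset Y$ be smooth subvarieties of a projective space. Then
$$\deg F\cdot\deg Y\geq\int_F(1+H)^{\dim F+\dim Y+1}\,c(T_Y)^{-1}.$$
\end{lemma}

\begin{proof}
Consider the ruled join $J=\nP(\sO(1,0)\oplus\sO(0,1))$ over $F\times Y$. The top self-intersection of $\sO_J(1)$ is $\deg F\cdot\deg Y$. The differences of corresponding coordinates on the two factors are sections of $\sO_J(1)$. Their zero scheme is a copy of $F$ lying over the diagonal, and its normal bundle is an extension of $T_Y|_F$ by $\sO_F$. By \cite[Proposition 4.4]{Ful98}, the left side minus the right side is the top self-intersection of a globally generated line bundle on the blowup of $J$ along $F$.
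\end{proof}

\begin{proposition}\label{fibration}
Assume that $n\geq16\beta$. There are a dense open set $X_0\subset X$ and a smooth proper morphism $\varphi:X_0\to B_0$, with connected fibers, onto a smooth variety of dimension $k\leq\beta$, with the following properties. Let $F$ be a general fiber, $\delta$ its degree and $c$ its codimension in $\Span F$. Then
\begin{enumerate}
\item $c\leq2\beta+k$;
\item $d\geq\binom{n-c}{k}\delta$;
\item every point of $X$ lies on a subvariety of $X$ of dimension $n-k$ and degree at most $\delta$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $x\sim x'$ if $\dim(T_x\cap T_{x'})\geq n-2\beta$. This relation is closed. It is transitive by Lemma \ref{gap}, because $n-4\beta\geq2\beta$. The proof of that lemma shows that the equivalence class of $x$ contains $Y_x$. By generic flatness, sending a point to its class, with the reduced structure, defines a morphism $\psi$ from a dense open subset of $X$ to $\Hilb(X)$.

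Choose $B_0$ inside the image of $\psi$, open and dense in its closure. Let $\Gamma\subset X\times B_0$ be the closure of the graph of $\psi$ over $B_0$. If $(x,b)\in\Gamma$, then $x$ belongs to the class $b$. So $\Gamma\to X$ is injective and birational, and it is an open immersion by Zariski's main theorem. We obtain a proper morphism $\varphi:X_0=\Gamma\to B_0$ whose fibers lie in equivalence classes. The fiber through a general point $x$ contains a dense subset of $Y_x$, so $k\leq\beta$. After taking the Stein factorization and shrinking $B_0$, the morphism is smooth with connected fibers. The limits of its fibers are cycles of dimension $n-k$ and degree $\delta$ which cover $X$. This gives (3).

Any two points of $F$ are equivalent, so $\dim\Sec F\leq n+2\beta$ by Terracini's lemma. Zak's theorem on linear normality (\cite{Zak93}, \cite[Theorem 3.4.26]{Laz04}) says that a smooth variety $F$ with $\Sec F\neq\Span F$ satisfies $\dim\Sec F\geq\frac32\dim F+1$. Since $\frac32(n-\beta)\geq n+2\beta$, we must have $\Sec F=\Span F$. This proves (1).

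The normal bundle of $F$ in $X$ is trivial, so $c(T_X|_F)=c(T_F)$. If $N$ is the normal bundle of $F$ in $\Span F$, Lemma \ref{join} therefore reads
$$\delta d\geq\int_F(1+H)^{n-c}\,c(N).$$
All terms on the right are nonnegative because $N$ is globally generated. By the self-intersection formula, the top Chern class of $N$ is numerically $\delta H^c$. It contributes $\binom{n-c}{k}\delta^2$, and (2) follows.
\end{proof}

\section{Regularity bounds from a generic projection}

\noindent We now estimate the fibers of a generic projection of $X$ to $\nP^{n+1}$ and deduce a first regularity bound. Fix a countable field $K\subset\nC$ over which $X$ is defined. Choose linear forms $y_0,\dots,y_{n+1}$ whose coefficients are algebraically independent over $K$. They define a finite morphism $\pi:X\to\nP^{n+1}$. For $x\in X$, let $\mf a_x\subset\sO_{X,x}$ be the ideal of the fiber through $x$ and let $\overline{\mf a}_x$ be its integral closure. Denote by $\rho_x$ the embedding dimension of $\sO_{X,x}/\mf a_x$, and set
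$$\lambda_x=l(\sO_{X,x}/\overline{\mf a}_x),\qquad \rho=\min\{\beta,\lfloor\sqrt n\rfloor\},$$
where $l$ denotes length. We refer to \cite{HS06} for reductions, Rees valuations and multiplicities.

Part (2) of the next lemma is a transversality statement in the spirit of Mather \cite{Mat73} and Beheshti-Eisenbud \cite{BE10}. The device of showing that a space of constant deformations is a module comes from their work. We claim no originality for the statement, but give a full proof.

\begin{lemma}\label{mather}
\textup{(1)} For every $x\in X$ one has $\rho_x\leq\rho$.

\textup{(2)} For every fiber $Z$ of $\pi$ one has $\sum_{x\in Z}\lambda_x\leq n+1$.
\end{lemma}

\begin{proof}
(1) The fiber through $x$ is $X\cap\Pi$ for a linear space $\Pi$, and $\rho_x=\dim(T_x\cap\Pi)$. Since $Y_x\cap\Pi$ is finite, Lemma \ref{tangent} gives $\rho_x\leq\beta$. By Kleiman's transversality theorem, the locus $\{\rho_x\geq s\}$ is empty or has codimension $s(s+1)$. Hence $\rho_x\leq\sqrt n$.

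(2) We may assume that $Z$ lies in the affine open set $\{y_{n+1}\neq0\}$ of $X$. Let $S$ be its coordinate ring and $L$ its function field. The ideal of $Z$ is generated by the functions $t_i=y_i/y_{n+1}-b_i$ for $0\leq i\leq n$, with $b_i\in\nC$. After a general $\mathbb Q$-linear change of $y_0,\dots,y_n$, the ideal $(t_1,\dots,t_n)$ is a reduction of $\mf a_x$ for each $x\in Z$. Let $\mathcal V$ be the set of Rees valuations of these parameter ideals, normalized by $v(t_1)=1$. Each $v\in\mathcal V$ restricts on $\nC(t_1,\dots,t_n)$ to the order of vanishing at the origin. The ideal
$$I=\{s\in S\mid v(s)\geq1\text{ for all }v\in\mathcal V\}$$
contains $t_0$ and has colength $\sum_{x\in Z}\lambda_x$. Define an $S$-linear map
$$\Psi:S^{n+1}\longrightarrow\bigoplus_{v\in\mathcal V}L/\{v\geq1\},\qquad
\Psi(s_0,\dots,s_n)=s_0-\sum_{i=1}^ns_i\frac{\partial t_0}{\partial t_i}.$$
The derivatives are taken with respect to the transcendence basis $t_1,\dots,t_n$ of $L$ over $\nC$.

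Adjoin the coefficients of $y_{n+1}$ to $K$, so that $S=S_K\otimes_K\nC$. A $K$-derivation $\partial$ of $\nC$ then acts on $S$ and on $L$. We claim that
\begin{equation}\label{der}
\Psi(\partial t_0,\dots,\partial t_n)=0.
\end{equation}
The derivation $\partial'=\partial-\sum_{i=1}^n(\partial t_i)\frac{\partial}{\partial t_i}$ of $L$ extends $\partial|_\nC$ and kills $t_1,\dots,t_n$. We have to show that $v(\partial't_0)\geq1$ for $v\in\mathcal V$. Let $\Omega$ be an algebraic closure of $\nC(t_2/t_1,\dots,t_n/t_1)$. The valuation $v$ is induced by an embedding of $L$, over $\nC(t_1,\dots,t_n)$, into the field of Puiseux series in $t_1$ over $\Omega$. Derivations extend uniquely along algebraic extensions, so $\partial'$ acts on these series coefficient by coefficient. Thus $v(\partial't_0)\geq v(t_0)\geq1$, which proves \eqref{der}.

Let $\epsilon_0,\dots,\epsilon_n$ be the standard basis of $S^{n+1}$, and let $Q$ be the $\nC$-span of the elements $\Psi(\epsilon_i)$. Given $i$ and $y\in V$, algebraic independence provides a derivation $\partial$ with $\partial y_i=y$ and $\partial y_j=0$ for $j\neq i$. For this derivation \eqref{der} becomes
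$$\frac{y}{y_{n+1}}\Psi(\epsilon_i)=\sum_j(\partial b_j)\Psi(\epsilon_j)\in Q.$$
The functions $y/y_{n+1}$ generate $S$, so $Q$ is an $S$-module. It has dimension at most $n+1$ and contains $S\cdot\Psi(\epsilon_0)\cong S/I$.
\end{proof}

We shall use two classical facts about an ideal $\mf b$ of finite colength in a regular local ring $P$ of dimension $s\geq1$ containing $\nC$. Its multiplicity satisfies
$$l(P/\mf b)\leq\mult(\mf b)=\mult(\overline{\mf b})\leq s!\,l(P/\overline{\mf b}),$$
the last inequality being due to Lech \cite{Lec60}. Moreover $\overline{\mf b}^{\,s}\subset\mf b$ by the Brian\c con-Skoda theorem \cite[Chapter 13]{HS06}.

\begin{lemma}\label{length}
Let $x\in X$. Then
\begin{enumerate}
\item $\mf m_x^{\rho\lambda_x}\subset\mf a_x$ and $l(\sO_{X,x}/\mf a_x)\leq\rho!\,\lambda_x$;
\item if $x$ lies on a subvariety $Y\subset X$ of codimension $k\geq1$ and degree at most $\delta$, then $l(\sO_{X,x}/\mf a_x)\leq\delta\,k!\,\lambda_x$.
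\end{enumerate}
\end{lemma}

\begin{proof}
(1) This is clear if $\rho_x=0$. Otherwise divide $\sO_{X,x}$ by $n-\rho_x$ elements of $\mf a_x$ with independent differentials. The quotient is regular of dimension $\rho_x\leq\rho$. Since $\mf m_x^{\lambda_x}\subset\overline{\mf a}_x$, both assertions follow from the facts just recalled.

(2) Let $p_1,\dots,p_{n-k}$ be general linear combinations of the linear forms defining the fiber. They are a regular sequence in the completion $\widehat\sO$ of $\sO_{X,x}$ and a system of parameters of $\sO_{Y,x}$. Let $\mu$ be the multiplicity of the local ring $\widehat\sO/(p)$. By \cite[Section 12.4]{Ful98}, $\mu$ is at most the intersection multiplicity of $Y$ and $\{p=0\}$ at $x$. So $\mu\leq\delta$ by B\'ezout's theorem.

For general $z_1,\dots,z_k\in\mf m_x$, the Cohen-Macaulay ring $\widehat\sO/(p)$ is free of rank $\mu$ over $P=\nC[[z_1,\dots,z_k]]$. The preimage $\mf b\subset P$ of $\overline{\mf a}_x\widehat\sO$ has colength at most $\lambda_x$. Hence a minimal reduction $\mf q$ of $\mf b$ has colength $\mult(\mf b)\leq k!\,\lambda_x$. Now $(p,\mf q)\widehat\sO$ is a parameter ideal contained in $\overline{\mf a}_x\widehat\sO$, and therefore
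\[
l(\sO_{X,x}/\mf a_x)\leq\mult(\overline{\mf a}_x)\leq l(\widehat\sO/(p,\mf q))=\mu\,l(P/\mf q)\leq\delta\,k!\,\lambda_x.\qedhere
\]
\end{proof}

The passage from the fibers to $X$ is Lazarsfeld's argument \cite{Laz87}, with generators of higher degree as in \cite{Kwa98,Kwa00}; see also \cite[Section 3]{Niu15}.

\begin{proposition}\label{projection}
Let $\theta\geq1$ be an integer such that $l(\sO_{X,x}/\mf a_x)\leq\theta\lambda_x$ for all $x\in X$. Then
$$\reg X\leq d-e+1+2\rho\,\theta\,(n+1)^2.$$
\end{proposition}

\begin{proof}
By \cite[Theorem 2.2]{Niu15}, a finite subscheme $Z\subset\nP^r$ with $\mf m_x^{a_x}\sO_{Z,x}=0$ at each of its points is $(\sum a_x)$-regular. Set $m=\rho(n+1)\geq2$. Lemmas \ref{mather} and \ref{length} show that every fiber of $\pi$ is $m$-regular and has length at most $\theta(n+1)$. Set $\nu=\theta(n+1)+n$. The $\nu$-tuples of forms of degree $m$ which fail to span the structure sheaf of a given fiber have codimension at least $n+1$. As $\dim\pi(X)=n$, a general $\nu$-tuple spans all of them. Adding the constant $1$ and $e-1$ linear forms which complete the $y_i$ to a basis of $V$, we get an exact sequence on $\nP^{n+1}$
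$$0\longrightarrow\sK\longrightarrow\sO\oplus\sO(-1)^{e-1}\oplus\sO(-m)^{\nu}\longrightarrow\pi_*\sO_X\longrightarrow0.$$
The sheaf $\pi_*\sO_X$ is Cohen-Macaulay of codimension one. So $\sK$ is locally free of rank $e+\nu$, and $\det\sK=\sO(-d-e+1-m\nu)$.

We have $H^i(\sK(1-i))=0$ for $0\leq i\leq n$. This follows from nondegeneracy for $i=0$, from $H^0(\sO_X)=\nC$ for $i=1$, and from Kodaira vanishing for $i\geq2$. By Serre duality, $\sK^\vee$ is $(-2)$-regular. Regularity is subadditive for tensor products of vector bundles \cite[Section 1.8]{Laz04}. Hence $\sK=\wedge^{e+\nu-1}\sK^\vee\otimes\det\sK$ is $q$-regular, where
$$q=d-e+1+(m-2)\nu.$$
The exact sequence now shows that every section of $\sO_X(q-1)$ comes from a form on $\nP^r$, and that $\sO_X$ is $(q-1)$-regular. Thus $\reg X\leq q$. Finally $\nu\leq2\theta(n+1)$.
\end{proof}

\section{Regularity bounds for varieties fibered over a curve}

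\noindent Throughout this section we assume that $n\geq16\beta$ and that $k=1$ in Proposition \ref{fibration}. Thus $c\leq2\beta+1$ and $\delta\leq d$. Let $B$ be the smooth completion of $B_0$ and let $g$ be its genus. The fibers of $\varphi$ are disjoint divisors on $X$, so $\varphi$ extends to a morphism $X\to B$.

Let $\sE$ be the image of $V\otimes\sO_B\to\varphi_*\sO_X(1)$. It is a vector bundle of rank $n+c$. Set $h=\deg\sE$ and define $M$ by the exact sequence
$$0\longrightarrow M\longrightarrow V\otimes\sO_B\longrightarrow\sE\longrightarrow0.$$
We identify $X$ with the graph of $\varphi$. It then has codimension $c$ in the scroll
$$W=\nP(\sE)\subset B\times\nP^r.$$
Let $\Phi$ be the class of a fiber of $W\to B$. The fiber $W_x\subset B$ of $W$ over a point $x\in\nP^r$ is the zero scheme of the evaluation map $\ev_x:M\to\sO_B$. The morphism $W\to\nP^r$ need not be an embedding. Its failure is measured by the closed set
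$$\Sigma=\{x\in\nP^r\mid W_x\text{ contains a subscheme of length }2\}.$$

\begin{lemma}\label{scroll}
With the above notation one has
\begin{enumerate}
\item $h\leq(c+1)d/\delta\leq d$;
\item $\dim\Sigma\leq2c+1$;
\item $g\leq1+h^2/(n-c-2)^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Take $n-1$ general linear forms. They define a quotient bundle $\sE'=\sE/\sO_B^{n-1}$ of rank $c+1$ and degree $h$. They also cut out a smooth curve $X_1\subset X$, of degree $\delta$ over $B$. A general zero-dimensional linear section of $F$ spans a $\nP^c$, so $\sE'\to\varphi_*\sO_{X_1}(1)$ is injective. In particular $\delta\geq c+1$.

Let $B'\to B$ be the Galois closure of $X_1\to B$, of degree $a$, and let $\sigma_1,\dots,\sigma_\delta:B'\to X_1$ be the morphisms over $B$. The pullback of $\sE'$ injects into $\bigoplus\sigma_i^*\sO_{X_1}(1)$, and hence into the sum of some $c+1$ of these line bundles. Each has degree $ad/\delta$. Taking determinants gives $ah\leq(c+1)ad/\delta$.

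(2) For a subscheme $\zeta\subset B$ of length $2$, let $K_\zeta$ be the kernel of $V^\vee\to H^0(M^\vee|_\zeta)$. Then $\Sigma$ is the union of the projectivizations of the $K_\zeta$. The subschemes $\zeta$ form a surface, so it suffices to show that $\dim K_\zeta\leq2c$.

We regard $K_\zeta$ as the space of constant sections in $H^0(\sE^\vee|_\zeta)$, a vector space of dimension $2n+2c$. Let $\widehat X$ be the relative affine cone over $X$ in the total space of $\sE^\vee$. Let $\widehat X_\zeta\subset H^0(\sE^\vee|_\zeta)$ be the set of sections which factor through $\widehat X$. These sets form a closed family of cones as $\zeta$ varies. For reduced $\zeta$, the cone $\widehat X_\zeta$ is the product of the cones over two fibers of $\varphi$ and has dimension $2n$. By semicontinuity, $\dim\widehat X_\zeta\geq2n$ for every $\zeta$.

If $\dim K_\zeta>2c$, then $K_\zeta\cap\widehat X_\zeta$ contains a nonzero vector, representing a point $x\in\nP^r$. This means that $\zeta\times\{x\}$ is a subscheme of $X\subset B\times\nP^r$. That is impossible, since $X\to\nP^r$ is an embedding.

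(3) Cut $W$ by $2c+2$ general hyperplanes. By (2), we obtain a projective bundle $W'$ over $B$ which is embedded in $\nP^r$. It has dimension $n'=n-c-2$ and degree $h$, and
$$c(T_{W'})=\bigl(1-(2g-2)\Phi\bigr)\bigl((1+H)^{n'}-h\Phi(1+H)^{n'-1}\bigr).$$
Lemma \ref{join} with $F=Y=W'$ gives the classical inequality $h^2\geq(2n'+1)h+n'(n'+1)(g-1)$, and (3) follows.
\end{proof}

Fix a line bundle $A$ on $B$ of degree $2g+h+cd$, and use the same letter for its pullbacks. It is globally generated, and $U=H^0(B,A)$ has dimension
$$u=g+h+cd+1.$$
We note that
\begin{equation}\label{h1}
H^1(B,M'\otimes A)=0\quad\text{for every subsheaf }M'\subset V\otimes\sO_B\text{ with }\deg M'\geq-h.
\end{equation}
Indeed, all subsheaves of $M'$ have degree at most $0$. So an invertible quotient of $M'$ has degree at least $-h$, and there is no nonzero map $M'\to\omega_B\otimes A^{-1}$. Let $R_j\subset H^0(X,\sO_X(j))$ denote the image of $S^jV$.

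\begin{lemma}\label{twist}
For $j\geq cd$ one has $H^0(X,A(j))=U\cdot R_j$.
\end{lemma}

\begin{proof}
The kernel of $S^jV\otimes\sO_B\to S^j\sE$ is a quotient of $M\otimes S^{j-1}V$. By \eqref{h1}, the map $U\otimes S^jV\to H^0(W,A(j))$ is therefore surjective. It remains to prove that $H^1(W,\sI_{X/W}\otimes A(j))=0$, and we may assume $c\geq1$.

We claim that $X$ is cut out in $B\times\nP^r$, as a scheme, by sections of line bundles $L\boxtimes\sO(i)$ with $\deg L\leq d$ and $i\leq d$. The subscheme $B\times X$ is cut out by forms of degree $d$ \cite[Section 1.8]{Laz04}. So it suffices to find, for each $(b,x)\in B\times X$, such a section which vanishes on the graph of $\varphi$ and generates its ideal in $\sO_{B\times X,(b,x)}$.

Choose a linear projection $y:X\to\nP^n$ whose center misses $X$, $T_x$ and the cone over $\varphi^{-1}(b)$ with vertex $x$. This is possible because these sets have dimension at most $n$. The image of $(\varphi,y):X\to B\times\nP^n$ is a divisor. Its reduced equation $\sigma$ is a section of some $L\boxtimes\sO(i)$ with $\deg L\leq d$ and $i\leq\delta\leq d$. If $\varphi(x)\neq b$, then $\sigma$ does not vanish at $(b,y(x))$. If $\varphi(x)=b$, then $x$ is the only point of $X$ over $(b,y(x))$, and $y$ is \'etale at $x$. The divisor is then \'etale over $\nP^n$ at this point, so $\sigma$ has nonzero derivative in the direction of $B$. In both cases the pullback of $\sigma$ has the required property, and the claim is proved.

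We now argue as in \cite{BEL91}. Let $\widetilde W$ be the blowup of $W$ along $X$, with exceptional divisor $E$. By the claim, $dH+d\Phi-E$ is nef. Since $K_W\equiv-(n+c)H+(2g-2+h)\Phi$, we have
$$A+jH-E-K_{\widetilde W}\equiv c\,(dH+d\Phi-E)+(j+n+c-cd)H+2\Phi.$$
This class is nef and big, because $H$ and $\Phi$ are nef and $H+\Phi$ is ample on $W$. The Kawamata-Viehweg theorem gives the desired vanishing.
\end{proof}

To remove the twist by $A$ we use the matrix of linear forms introduced in \cite{GLP83}, which was applied to embedded scrolls in \cite{Ber02,NP17}. In our situation it may drop rank along $\Sigma$. We compensate for this by Mumford's double point divisor
$$D=(d-n-2)H-K_X.$$
Mumford showed that the conductors of general projections of $X$ onto hypersurfaces span a base point free subspace $\Gamma\subset H^0(X,\sO_X(D))$ (\cite{BM93}, see also \cite[Section 2]{KP20}). A section lying in such a conductor descends to the hypersurface, and hence comes from a form. Thus
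\begin{equation}\label{cond}
\Gamma\cdot H^0(X,\sO_X(jH-D))\subset R_j\quad\text{for all }j.
\end{equation}

\begin{proposition}\label{curve}
Under the assumptions of this section, $\reg X\leq g+(3c+4)d+2$.
\end{proposition}

\begin{proof}
Let $G$ be the kernel of $U\otimes\sO_B\to A$. It has rank $u-1$ and determinant $A^{-1}$. The subspace $U'=H^0(B,M\otimes A)\subset V\otimes U$ gives a matrix of linear forms
$$\alpha:U'\otimes\sO_X(-1)\longrightarrow U\otimes\sO_X.$$
Its value at $x\in X$ is the map induced by $\ev_x$. Since $\ev_x$ vanishes at $b=\varphi(x)$, the image of $\alpha$ lies in $\varphi^*G$. If $x\notin\Sigma$, then $\ev_x$ has image exactly $\sO_B(-b)$. Applying \eqref{h1} to its kernel, we see that $U'\to H^0(B,A(-b))$ is surjective. Hence $\alpha$ maps onto $\varphi^*G$ away from $\Sigma$.

Consider the Eagon-Northcott complex of $\alpha:U'\otimes\sO_X(-1)\to\varphi^*G$. Its terms are $\sN_0=\sO_X$ and
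$$\sN_i=\wedge^{u-2+i}U'\otimes\varphi^*(S^{i-1}G^\vee)\otimes A(2-u-i),\qquad i\geq1.$$
It is exact away from $\Sigma$. Its first map is given by the sections
$$s=\alpha(w_1)\wedge\dots\wedge\alpha(w_{u-1})\in H^0(X,A^{-1}(u-1)),\qquad w_i\in U'.$$
For $w\in U$, the product $sw$ is the determinant $\alpha(w_1)\wedge\dots\wedge\alpha(w_{u-1})\wedge w$, which is a form of degree $u-1$. Thus $sU\subset R_{u-1}$, and Lemma \ref{twist} gives
\begin{equation}\label{minor}
s\cdot H^0(X,A(j-u+1))\subset R_j\quad\text{for }j\geq u-1+cd.
\end{equation}

By Lemma \ref{scroll}(2), we can choose $2c+2$ sections in $\Gamma$ without a common zero on $\Sigma\cap X$. Let $\sC_\bullet$ be the tensor product of their Koszul complex with $\sN_\bullet$. At every point of $X$ one of the two factors is split exact, so
$$\cdots\longrightarrow\sC_2\longrightarrow\sC_1\longrightarrow\sC_0=\sO_X\longrightarrow0$$
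is exact.

Set $j=u+(2c+3)d$. We claim that $H^q(X,\sC_{q+1}(j))=0$ for $1\leq q\leq n$. A globally generated bundle on a curve, such as $S^{i-1}G^\vee\otimes A$, has a filtration whose quotients are line bundles of nonnegative degree. So $\sC_{q+1}(j)$ has a filtration whose quotients are line bundles of class $a\Phi+j'H-tD$, with
$$a\geq0,\qquad j'\geq j-u+1-n,\qquad 0\leq t\leq2c+2.$$
Such a class can be written as
$$K_X+a\Phi+D+t\bigl(K_X+(n+1)H\bigr)+\bigl(j'-(d-n-2)-t(d-1)\bigr)H.$$
The divisors $\Phi$, $D$ and $K_X+(n+1)H$ are nef, and the last coefficient is positive. The claim follows from Kodaira vanishing.

Consequently $H^0(\sC_1(j))\to H^0(\sO_X(j))$ is surjective. Its image lies in $R_j$ by \eqref{cond} and \eqref{minor}, so $H^1(\nP^r,\sI_X(j))=0$. Since $D$ is nef, Kodaira vanishing also shows that $\sO_X$ is $(d-1)$-regular. Therefore
$$\reg X\leq j+1=g+h+(3c+3)d+2,$$
and $h\leq d$ by Lemma \ref{scroll}(1).
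\end{proof}

\section{Regularity bounds for arbitrary smooth varieties}

\noindent It remains to compare the error term of Proposition \ref{projection} with the degree when the base of the fibration has dimension at least two.

\begin{proposition}\label{higher}
Assume that $n\geq16\beta$, and let $k$ be as in Proposition \ref{fibration}.
\begin{enumerate}
\item If $k=2$, then $\reg X\leq d-e+1+15.2\,\beta d$.
\item If $k\geq3$, then $\reg X\leq d-e+1+178\,\rho d/n$.
\end{enumerate}
\end{proposition}

\begin{proof}
Note that $n\geq16k$, and set $s=\min\{k,\lfloor\sqrt n\rfloor\}$. By Lemma \ref{length} and Proposition \ref{fibration}(3), we may take $\theta=\delta\,s!$ in Proposition \ref{projection}. Since $c\leq3\beta$ and $s\leq k\leq\beta$, Proposition \ref{fibration}(2) gives
$$d\geq\delta\binom{n-c}{s}\geq\frac{\delta}{s!}\Bigl(\frac{3n}4\Bigr)^s.$$
Hence
$$\reg X\leq d-e+1+2\rho(n+1)^2w_s\,d,\qquad\text{where }w_s=(s!)^2\Bigl(\frac4{3n}\Bigr)^s.$$
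If $k=2$, then $n\geq32$, $s=2$ and $w_2=64/(9n^2)$. As $2\cdot(33/32)^2\cdot64/9<15.2$ and $\rho\leq\beta$, we get (1).

If $k\geq3$, then $n\geq48$ and $s\geq3$. We claim that $w_s\leq w_3=256/(3n^3)$. Indeed, if $s\geq4$ then $n\geq64$, so $s+4\leq\frac32\sqrt n$. The inequality of arithmetic and geometric means gives
$$\frac{w_s}{w_3}=\prod_{i=4}^s\frac{4i^2}{3n}\leq\Bigl(\frac{(s+4)^2}{3n}\Bigr)^{s-3}\leq1.$$
As $2\cdot(49/48)^2\cdot256/3<178$, we get (2).
\end{proof}

We can now prove the two theorems of the introduction.

\begin{proof}[Proof of Theorem \ref{main}]
We show that $\reg X\leq16\beta d$. If $n<16\beta$, this follows from the first bound in \eqref{known}. So assume that $n\geq16\beta$, and take $k$, $c$ and $\delta$ from Proposition \ref{fibration}.

If $k=0$, then $e=c\leq2\beta$, and the second bound in \eqref{known} applies. If $k=2$, then $\beta\geq2$, and Proposition \ref{higher} gives $\reg X\leq d+15.2\,\beta d\leq16\beta d$. If $k\geq3$, it gives $\reg X\leq d+4\beta d$, because $\rho\leq\beta$ and $n\geq48$.

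Finally let $k=1$. If $\delta(n+1)^2\leq7d$, we apply Proposition \ref{projection} with $\theta=\delta$, as allowed by Lemma \ref{length}(2). This gives $\reg X\leq d+14\beta d$. Suppose instead that $d/\delta<(n+1)^2/7$. We have $n+1\leq17n/16$ and $n-c-2\geq n-5\beta\geq11n/16$. So Lemma \ref{scroll} yields
$$g\leq1+\frac{(c+1)d^2}{\delta(n-c-2)^2}\leq1+\frac17\Bigl(\frac{17}{11}\Bigr)^2(c+1)d\leq1+0.35\,(c+1)d.$$
Since $c+1\leq2\beta+2\leq4\beta$ and $d\geq2$, Proposition \ref{curve} gives
\[
\reg X\leq3+d+3.35\,(c+1)d\leq3+14.4\,\beta d\leq16\beta d.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{asym}]
If $n<16\beta$, we take $\theta=\rho!$ in Proposition \ref{projection}. Since $\rho\leq4\sqrt\beta$, the error term is $\exp(O(\sqrt\beta\log2\beta))$, which is $O(d/\sqrt\beta)$. If $n\geq16\beta$ and $k\geq3$, the error term in Proposition \ref{higher}(2) is at most $178d/\sqrt n\leq45d/\sqrt\beta$. In the remaining cases $k\leq2$, and $\varphi$ is an almost holomorphic map as in the statement.

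For the last assertion, suppose that $n\geq16\beta$. If $k=0$, then $e\leq2\beta\leq n/8$. If $k\geq1$, the closure of the preimage of a divisor on $B_0$ is a nonzero effective divisor which misses a general fiber of $\varphi$. It is not ample, so $X$ does not have Picard number one.
\end{proof}

\begin{remark}
In the exceptional cases of Theorem \ref{asym}, the general fiber is a smooth variety whose dimension is more than twice its codimension in its span. Hartshorne's conjecture predicts that such a fiber is a complete intersection. By Theorem \ref{asym}, these three cases are the only ones that must be treated in order to remove the logarithm from Theorem \ref{main}.
\end{remark}

\end{document}
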